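# Finite L-packets and discrete L-parameters for reductive groups over local function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a local field of characteristic $p>0$, with no restriction on $p$. We prove that the Genestier–Lafforgue parametrization of the irreducible representations of $G$ has finite fibers. We also prove that it sends discrete series to semisimplifications of discrete L-parameters, a point left open by Gan, Harris and Sawin. As an application, Mœglin's reducibility criterion holds for all supercuspidal representations of symplectic groups in positive characteristic.

## 1. Introduction

Let $F$ be a local field of characteristic $p>0$, and let $G$ be a connected reductive $F$-group. Genestier and V. Lafforgue [GL] attach a semisimple parameter $\phi_\pi:W_F\to{}^LG$ to each irreducible smooth representation $\pi$ of $G(F)$. By Li-Huerta [LH], it is also the Fargues–Scholze parameter [FS].

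For an L-parameter $\varphi:W_F\times \mathrm{SL}_2\to{}^LG$, put
$$\varphi^{ss}(\omega)=\varphi\big(\omega,\mathrm{diag}(|\omega|^{1/2},|\omega|^{-1/2})\big).$$
Call $\varphi$ *discrete* if every torus in its centralizer $Z_{\hat G}(\varphi)$ is central in $\hat G$. We prove two of the basic assertions of the local Langlands conjecture, for all $G$ and all $p$.

**Theorem A.** *The map $\pi\mapsto\phi_\pi$ has finite fibers.*

**Theorem B.** *If $\pi$ is essentially square-integrable, then $\phi_\pi=\varphi_\pi^{ss}$ for a discrete L-parameter $\varphi_\pi$, unique up to conjugacy.*

**Corollary C.** *The map $\pi\mapsto\phi_\pi$ lifts to a map $\pi\mapsto\varphi_\pi$ to L-parameters which has finite fibers and is compatible with the Langlands classification. A representation is tempered if and only if its parameter is tempered. It is essentially square-integrable if and only if its parameter is discrete.*

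For the next statement, identify supercuspidal representations of $\mathrm{GL}_m(F)$ with irreducible representations of $W_F$. Let $S_a$ be the irreducible $a$-dimensional representation of $\mathrm{SL}_2$.

**Corollary D.** *Let $\pi$ be a supercuspidal representation of $\mathrm{Sp}_{2n}(F)$, and let $\rho$ be a unitary supercuspidal representation of $\mathrm{GL}_m(F)$. For real $s\ge1$, the induced representation $\rho|\det|^s\rtimes\pi$ is reducible if and only if $2s-1$ is the largest $a$ such that $\rho\boxtimes S_a\subset\varphi_\pi$. Writing $s_\rho$ for this $s$ when it exists,*
$$\varphi_\pi=\bigoplus_\rho\ \rho\boxtimes(S_{2s_\rho-1}\oplus S_{2s_\rho-3}\oplus\cdots).$$

One ingredient of Theorem A also holds over $p$-adic fields. Write $\Theta_\delta$ for the character and $\deg\delta$ for the formal degree of a discrete series representation $\delta$.

**Theorem E.** *Let $G$ be semisimple and simply connected over any non-archimedean local field.*

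1. *For each elliptic regular semisimple element $\gamma$, we have $\sup_\delta|\Theta_\delta(\gamma)|<\infty$.*
2. *Only finitely many $\delta$ have formal degree below a given bound.*

### What was known

* The local Langlands correspondence in characteristic $p$ is known for $\mathrm{GL}_n$ [LRS]. For split classical groups it is known under restrictions on $p$ [GV].
* Cotner and Feng [CF] proved finiteness of the fibers, over local fields of either characteristic, when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. Under those hypotheses they also showed that a supercuspidal representation has irreducible parameter exactly when it is non-singular. Their method relies on Yu's construction of supercuspidal representations.
* Gan, Harris and Sawin, with an appendix by Beuzart-Plessis [GHS], proved for $p>3$ that the parameter of a discrete series representation comes from an essentially *tempered* L-parameter. They state that they cannot show it is discrete.
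* Blondel, Henniart and Stevens [BHS] proved Corollary D for generic $\pi$. Gan and Lomelí [GLo] treated non-generic $\pi$ under a working hypothesis. In characteristic zero the criterion is due to Mœglin.
* Kim, Shin and Templier [KST] conjectured that $\Theta_\delta(\gamma)/\deg\delta\to0$. Their results, and those of Szumowicz [Sz], concern compactly induced supercuspidal representations. Theorem E gives the conjecture at elliptic elements of simply connected groups.

We use no construction or classification of supercuspidal representations. We do not prove surjectivity of $\pi\mapsto\varphi_\pi$ or describe the internal structure of its fibers. Our proofs of Theorems A and B do not apply to $p$-adic fields.

### Method

By Deligne's finiteness theorem, only finitely many global parameters have a given local parameter $\phi$ at one place and a fixed level elsewhere. We separate them with a Hecke operator and compare two trace formulas. The result is an identity
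$$\deg\pi=\sum_i c_i\,\overline{\Theta_\pi(\gamma_i)},$$
with fixed constants $c_i$ and finitely many fixed elliptic elements $\gamma_i$, valid for all supercuspidal $\pi$ with parameter $\phi$. Theorem E then gives Theorem A.

For Theorem B, a non-discrete parameter imposes a condition of positive codimension on local Galois deformations. A Taylor–Wiles argument shows that there are too many automorphic forms for this to be possible.

## 2. Parameters and reductions

Fix a prime $\ell\ne p$ and an isomorphism $\iota:\overline{\mathbb Q}_\ell\cong\mathbb C$, which we usually suppress. We use the finite Galois form of the L-group, and the following known facts.

**(P1)** [GL; LH; FS, Theorem I.9.6] The map $\pi\mapsto\phi_\pi$ agrees with class field theory for tori. It is compatible with normalized parabolic induction, twists, central characters, products and Weil restriction. It is compatible with pullback along homomorphisms that induce an isomorphism of adjoint groups. In particular, the restriction of $\phi_\pi$ to inertia depends only on the Bernstein block of $\pi$.

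**(P2)** [VL; GL] Let $\Pi$ be a cuspidal automorphic representation of a semisimple group $\mathbf G$ over a global function field $K$. There is a continuous semisimple L-homomorphism $\sigma_\Pi:\mathrm{Gal}(K^{sep}/K)\to{}^L\mathbf G(\overline{\mathbb Q}_\ell)$, unramified wherever $\Pi$ is unramified. Its restriction to $W_{K_x}$ has semisimplification $\phi_{\Pi_x}$ for every place $x$. We choose one such $\sigma_\Pi$ for each $\Pi$.

**(P3)** The L-parameters $\varphi$ with $\varphi^{ss}=\phi$ correspond to Weil–Deligne pairs $(\phi,N)$. They form finitely many conjugacy classes. The group $Z_{\hat G}(\varphi)$ is a maximal reductive subgroup of $Z_{\hat G}(\phi,N)$. Discrete parameters are essentially tempered, and at most one class over $\phi$ is essentially tempered (see [GHS, §3]).

**Lemma 2.1.** *It suffices to prove the following for absolutely almost simple, simply connected groups: Theorem B, and that each fiber contains finitely many supercuspidal representations.*

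*Proof.* An irreducible representation of $G(F)$ pulls back to a finite direct sum of irreducible representations of $G_{sc}(F)$ [Si]. Pullback preserves supercuspidality and essential square-integrability. Passing from ${}^LG$ to ${}^LG_{sc}$ changes neither the possible operators $N$ nor discreteness. The group $G_{sc}$ is a product of Weil restrictions of absolutely almost simple groups. So (P1) gives the reduction for Theorem B.

Now consider Theorem A. For a Levi subgroup $M$, only finitely many classes of semisimple parameters of $M$ map to a given $\phi$. Indeed, they all factor through one finitely generated quotient of $W_F$. Moreover $H^a/\!/H\to H'^a/\!/H'$ is finite for reductive groups $H\subset H'$ acting by simultaneous conjugation [Vi]. By (P1), it is therefore enough to count supercuspidal representations.

After pulling back to a $z$-extension, we may assume that $G_{der}$ is simply connected. Put $D=G/G_{der}$. By hypothesis, the supercuspidal representations with parameter $\phi$ have only finitely many possible constituents on $G_{der}(F)$.

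Suppose that two of them, $\pi$ and $\pi'$, share a constituent. The abelian group $G(F)/G_{der}(F)$ has an eigenvector in the finite-dimensional space $\mathrm{Hom}_{G_{der}(F)}(\pi,\pi')$. Hence $\pi'\cong\pi\otimes\eta$ for a smooth character $\eta$ of $D(F)$.

The corresponding cocycle $c:W_F\to\hat D=Z(\hat G)$ satisfies $c\phi=g\phi g^{-1}$ for some $g\in\hat G$. After changing $c$ by a coboundary, we may take $g\in\hat G_{der}$. Then $c$ takes values in the finite group $Z(\hat G)\cap\hat G_{der}$, and it factors through the finitely generated group $W_F/\ker\phi$. So there are finitely many possibilities for $\eta$. ∎

## 3. Characters and formal degrees

In this section $F$ is any non-archimedean local field, with residue characteristic $p$, and $G$ is semisimple and simply connected. We write $G$ also for $G(F)$.

Let $\mathcal B$ be the building of $G$, and fix a chamber $\mathfrak c$. The stabilizer $G_{\mathfrak f}$ of a facet $\mathfrak f$ fixes it pointwise. For an irreducible representation $V$, let $V_{\mathfrak f}$ be the space of invariants under the Schneider–Stuhler group $U^{(e)}_{\mathfrak f}$. Here $e$ is large and depends only on the Bernstein block of $V$. The Euler–Poincaré function of $V$ is
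$$f_V(g)=\sum_{\mathfrak f\subset\bar{\mathfrak c}}\frac{(-1)^{\dim\mathfrak f}}{\mathrm{vol}\,G_{\mathfrak f}}\,1_{G_{\mathfrak f}}(g)\,\mathrm{tr}(g^{-1}\mid V_{\mathfrak f}).$$
Extend $V\mapsto f_V$ antilinearly to the complexified Grothendieck group $\mathcal R$. The following facts hold in every characteristic.

**(E1)** [SS, III.4] We have $\mathrm{tr}\,V'(f_V)=EP(V,V')$, where $EP$ is the sesquilinear extension of $\sum_i(-1)^i\dim\mathrm{Ext}^i_G(V,V')$. It vanishes on irreducible representations with different cuspidal supports.

**(E2)** [SS, III.4; MS] If $\gamma$ is elliptic regular semisimple, then $\mathcal B^\gamma$ is a finite union of facets, and
$$\Theta_V(\gamma)=\sum_{\mathfrak f\subset\mathcal B^\gamma}(-1)^{\dim\mathfrak f}\,\mathrm{tr}(\gamma\mid V_{\mathfrak f}),\qquad \int_Gf_V(g^{-1}\gamma g)\,dg=\overline{\Theta_V(\gamma)}.$$

**(E3)** [OS] The form $EP$ is Hermitian and positive semidefinite. A discrete series representation $\delta$ has norm $1$ and is orthogonal to every other irreducible tempered representation. These statements follow from the $R$-group formula for $EP$ in [OS], since tempered representations span $\mathcal R$ modulo the radical. The Plancherel formula [Wa] then gives $f_\delta(1)=\deg\delta$. For the trivial representation, $f_{\mathbf 1}(1)\ne0$ [Se1].

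**(E4)** (Spectral density, due to Kazhdan; see [HL] for arbitrary $F$.) A function in $C_c^\infty(G)$ with trace zero on all irreducible representations is killed by all invariant distributions.

For supercuspidal $\pi$, the function $f_\pi$ has the same traces as a normalized matrix coefficient. By (E4) and the Selberg principle, its non-elliptic regular semisimple orbital integrals vanish.

Fix an elliptic regular semisimple element $\gamma$. Its centralizer $T$ is a compact torus, which we give volume $1$. Choose an open subgroup $J\subset T$ such that:

* the elements of $\gamma J$ are regular and pairwise non-conjugate in $G$;
* the Weyl discriminant $|D|$ is constant on $\gamma J$;
* $J$ fixes a neighbourhood of $\mathcal B^\gamma$ pointwise.

Fixed-point sets are convex, so the last condition gives $\mathcal B^{\gamma j}=\mathcal B^\gamma$ for all $j\in J$.

The next lemma replaces the elliptic orthogonality relations, whose usual proof assumes characteristic zero.

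**Lemma 3.1.** *For $V\in\mathcal R$, we have $\int_{\gamma J}|D(t)|\,|\Theta_V(t)|^2\,dt\le EP(V,V)$.*

*Proof.* The set $\Omega$ of conjugates of elements of $\gamma J$ is open and closed in $G$. By the Weyl integration formula and (E2),
$$b(V,V'):=\int_{\gamma J}|D|\,\overline{\Theta_V}\,\Theta_{V'}\,dt=\mathrm{tr}\,V'(1_\Omega f_V).$$
If $V$ lies in the radical of $EP$, then $\Theta_V$ vanishes on $\gamma J$, by (E1), (E4) and (E2). So $b$ descends to $\mathcal E=\mathcal R/\mathrm{rad}(EP)$.

The space $\mathcal E$ is an orthogonal direct sum over Bernstein blocks. Each summand is finite-dimensional, because the functions $f_V$ from one block span a finite-dimensional space. For fixed $V$, the functional $b(V,\cdot)$ is supported on finitely many blocks. Hence it equals $EP(V_1,\cdot)$ for some $V_1\in\mathcal R$.

The function $f_{V_1}-1_\Omega f_V$ has all traces zero. By (E4) and (E2), $\Theta_{V_1}=\Theta_V$ on $\gamma J$. Therefore
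$$EP(V_1,V_1)=b(V,V_1)=b(V,V)=EP(V_1,V).$$
Cauchy–Schwarz gives $b(V,V)^2\le b(V,V)\,EP(V,V)$. ∎

*Proof of Theorem E(1).* We use Burnside's device of averaging over Galois conjugates. Decompose each space $\delta_{\mathfrak f}$ in (E2) under $J$. This gives a finite expansion
$$\Theta_\delta(\gamma j)=\sum_{\theta\in\hat J}a_\theta\,\theta(j)\qquad(j\in J).$$
Each $a_\theta$ is a cyclotomic integer, because $\gamma$ acts with finite order on each $J$-eigenspace.

Put $C=(|D(\gamma)|\,\mathrm{vol}\,J)^{-1}$. For $\alpha\in\mathrm{Aut}(\mathbb C)$, we have $EP(\delta^\alpha,\delta^\alpha)=EP(\delta,\delta)=1$. Lemma 3.1 for $\delta^\alpha$ gives
$$\sum_\theta|\alpha(a_\theta)|^2\le C.$$
For a nonzero algebraic integer, the mean of the squared absolute values of its conjugates is at least $1$, by the arithmetic–geometric mean inequality. So at most $C$ of the $a_\theta$ are nonzero. Cauchy–Schwarz now gives $|\Theta_\delta(\gamma)|\le\sum_\theta|a_\theta|\le C$. ∎

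*Proof of Theorem E(2).* We first show that every compact open subgroup $H\subset G$ has open commutator subgroup.

Since $H$ is Zariski dense, the quotient $\mathfrak g/\sum_{h\in H}(\mathrm{Ad}\,h-1)\mathfrak g$ is the space of coinvariants of the algebraic group. This space is zero. Indeed, over $\bar F$, a maximal torus kills the root spaces in it. The root subgroups then kill the coroot vectors, and these span the Lie algebra of the torus because $G$ is simply connected. So for suitable $h_i\in H$, the map $(x_i)\mapsto\prod_i h_ix_ih_i^{-1}x_i^{-1}$ is a submersion at the identity. This proves the claim.

Let $I^+$ be the pro-$p$ radical of $G_{\mathfrak c}$, and give it volume $1$. Each open subgroup of $I^+$ has finite abelianization. By induction on the index, $I^+$ has finitely many open subgroups of each index. Irreducible representations of finite $p$-groups are monomial, so $I^+$ has finitely many smooth irreducible representations of each dimension.

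Given $a$, choose an open subgroup $H_a\subset I^+$ acting trivially in all of those of dimension less than $p^a$. Only finitely many discrete series have $H_a$-fixed vectors [Wa, VIII.1]. For any other $\delta$, every irreducible constituent of $\delta|_{I^+}$ has dimension divisible by $p^a$. Hence $p^a$ divides $\dim\delta_{\mathfrak f}$ for all $\mathfrak f\subset\bar{\mathfrak c}$. By (E3),
$$0<\deg\delta=\sum_{\mathfrak f\subset\bar{\mathfrak c}}(-1)^{\dim\mathfrak f}\frac{\dim\delta_{\mathfrak f}}{[G_{\mathfrak f}:I^+]}.$$
So $\deg\delta\ge p^a/\prod_{\mathfrak f}[G_{\mathfrak f}:I^+]$, and $a$ is arbitrary. ∎

## 4. An exact multiplicity formula

In §§4–6, $F$ has characteristic $p$, and $G$ is absolutely almost simple and simply connected. Choose a global function field $K$, a place $v$ with $K_v\cong F$, and a $K$-group $\mathbf G$ with $\mathbf G_{K_v}\cong G$ (see [GLo]).

Let $\mathbb F_q$ be the constant field of $K$, and let $\mathbb A$ be its adele ring. For a place $x$, write $k_x$ for the residue field, $q_x=|k_x|$ and $G_x=\mathbf G(K_x)$. Put $[\mathbf G]=\mathbf G(K)\backslash\mathbf G(\mathbb A)$, and write $m(\Pi)$ for cuspidal multiplicities. By Harder's theorems, $[\mathbf G]$ has finite volume, and the cusp forms of a given level are compactly supported and span a finite-dimensional space.

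Let $L/K$ be the minimal Galois extension over which $\mathbf G$ is of inner type. Fix a reductive model of $\mathbf G$ outside a finite set $S_0\ni v$. Call $x\notin S_0$ *good* if it splits completely in $L$. At a good place the model is split.

Fix distinct good places $w,y,z$ and an irreducible cuspidal representation $\rho_z$ of $\mathbf G(k_z)$. Inflate $\rho_z$ to $\mathbf G(\mathcal O_z)$. Its compact induction $\pi_z$ to $G_z$ is irreducible and supercuspidal. So every smooth $\rho_z$-isotypic function on $[\mathbf G]$ is a cusp form.

**Proposition 4.1.** *Let $U=\prod_{x\ne w}U_x$ be a compact open subgroup of $\mathbf G(\mathbb A^w)$, with $U_z=\mathbf G(\mathcal O_z)$ and $U_y$ pro-$p$. Let $\rho=\rho_z\boxtimes\rho'$ be a smooth finite-dimensional representation of $U$. Then*
$$\sum_\Pi m(\Pi)\,EP(\mathbf 1,\Pi_w)\dim\mathrm{Hom}_U(\rho,\Pi^w)=\mathrm{vol}[\mathbf G]\;f_{\mathbf 1}(1)\,\frac{\dim\rho}{\mathrm{vol}\,U},$$
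*where $f_{\mathbf 1}$ is the Euler–Poincaré function of the trivial representation of $G_w$.*

The proof compares the singular locus of an arithmetic group with the Tits building. The idea goes back to Serre [Se2, II.2.9], Brown and Quillen.

*Proof.* Let $\Lambda=\mathbf G(K)\cap U$, and let $X$ be the building of $G_w$. The stabilizers $\Lambda_{\mathfrak f}$ are finite. They embed in $U_y$, so they are $p$-groups.

By strong approximation, $[\mathbf G]/U=\Lambda\backslash G_w$. By (E1), the left side of the formula is the Euler characteristic of the complex $\mathrm{Hom}_\Lambda(C_*(X),\rho^\vee)$. Its terms are spaces of cusp forms, so they are finite-dimensional. The left side is therefore also the Euler characteristic of $C_*(X)\otimes_\Lambda\rho$.

Let $X'\subset X$ be the subcomplex of facets with nontrivial stabilizer. Steps 1–3 show that $C_*(X')\otimes_\Lambda\rho$ is exact. For a proper $K$-parabolic subgroup $P$ with unipotent radical $R_P$, let $X_P$ be the subcomplex of facets $\mathfrak f$ with $\Lambda_{\mathfrak f}\cap R_P\neq1$.

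*Step 1: $X_P$ has the homology of a point.* The group $R_P(K)$ is dense in $R_P(\mathbb A^w)$, so $\Lambda\cap R_P\ne1$. In characteristic $p$ this group is an increasing union of nontrivial finite groups $E$. For each $E$, the set $\bigcup_{1\ne g\in E}X^g$ is star-shaped about a fixed point of $E$. The complex $X_P$ is the increasing union of these sets.

*Step 2: for $\mathfrak f\subset X'$, the poset $\mathcal P_{\mathfrak f}=\{P:\mathfrak f\subset X_P\}$ is contractible.* For a nontrivial subgroup $E\subset\Lambda_{\mathfrak f}$, put $\mathcal P(E)=\{P:E\subset R_P\}$. These finitely many subposets are downward closed, they cover $\mathcal P_{\mathfrak f}$, and the family is closed under intersection. By the nerve lemma, it suffices to show that each is contractible.

Gille's theorem [Gi] states that if $[K:K^p]\le p$ and $\mathbf G$ is semisimple and simply connected, then every finite $p$-subgroup of $\mathbf G(K)$ lies in the unipotent radical of a $K$-parabolic subgroup. So $\mathcal P(E)$ is nonempty.

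Let $Y$ be the union of the corresponding open simplices in the spherical building of $\mathbf G/K$. It has the homotopy type of $\mathcal P(E)$. Any two points of $Y$ are represented by real cocharacters $\lambda,\mu$ of one maximal $K$-split torus. The group $E$ lies in $R_{P(\lambda)}\cap R_{P(\mu)}$, which is generated by the root groups that are positive on both $\lambda$ and $\mu$. Since $E\ne1$, the two points are not antipodal, and the geodesic between them lies in $Y$. So $Y$ contracts along geodesics to any of its points.

*Step 3: exactness.* By Step 2, there is a finite exact sequence of complexes of projective $\mathbb C[\Lambda]$-modules
$$\cdots\to\bigoplus_{P_0\subsetneq P_1}C_*(X_{P_1})\to\bigoplus_{P_0}C_*(X_{P_0})\to C_*(X')\to0.$$
Apply $\otimes_\Lambda\rho$. By Step 1, the $\Lambda$-orbit of a chain $P_0\subsetneq\dots\subsetneq P_i$ contributes a complex that computes $H_*(\Lambda\cap P_0,\rho)$.

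The normal subgroup $\Lambda\cap R_{P_0}$ is locally finite, so it has no higher homology with coefficients in $\rho$. Its closure in $U$ contains $R_{P_0}(K_z)\cap\mathbf G(\mathcal O_z)$. Since $\rho_z$ is cuspidal, its coinvariants on $\rho$ vanish too. Hence $H_*(\Lambda\cap P_0,\rho)=0$, and $C_*(X')\otimes_\Lambda\rho$ is exact.

*Step 4: the constant.* The left side of the formula is therefore $e(\Lambda)\dim\rho$. Here $e(\Lambda)$ is the number of free $\Lambda$-orbits of facets, counted with sign $(-1)^{\dim\mathfrak f}$. There are finitely many such orbits, because $\Lambda$ has finite covolume.

Shrink $U_y$ through open normal subgroups with trivial intersection. This gives subgroups $U_j\subset U$ and $\Lambda_j\subset\Lambda$, and $[\Lambda:\Lambda_j]=[U:U_j]$ by strong approximation. Apply what we have proved to $(U_j,\rho_z)$ and to $(U,\mathrm{Ind}_{U_j}^U\rho_z)$. The left sides agree, so $e(\Lambda_j)=[\Lambda:\Lambda_j]\,e(\Lambda)$. Counting free $\Lambda_j$-orbits gives
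$$e(\Lambda)=\sum_{\mathfrak f\in\Lambda\backslash X,\ \Lambda_{\mathfrak f}\cap\Lambda_j=1}\frac{(-1)^{\dim\mathfrak f}}{|\Lambda_{\mathfrak f}|}.$$
Let $j\to\infty$. By dominated convergence,
$$e(\Lambda)=\sum_{\mathfrak f\in\Lambda\backslash X}\frac{(-1)^{\dim\mathfrak f}}{|\Lambda_{\mathfrak f}|}=\mathrm{vol}(\Lambda\backslash G_w)\,f_{\mathbf 1}(1).$$
Finally, $\mathrm{vol}(\Lambda\backslash G_w)\,\mathrm{vol}\,U=\mathrm{vol}[\mathbf G]$. ∎

### Auxiliary data

At a good place $x$, let $T$ be a split maximal torus with Weyl group $W$. Let $I_x$ be an Iwahori subgroup with pro-$p$ radical $I_x^+$, so that $I_x/I_x^+=T(k_x)$. We use three standard facts about principal series [Ro; Rod].

* An irreducible representation containing a character $\eta$ of $I_x/I_x^+$ is a subquotient of a principal series $i(\tilde\eta)$, with $\tilde\eta$ extending $\eta$. On inertia, its parameter is therefore the map $\hat\eta:k_x^\times\to\hat T$ dual to $\eta$.
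* As a representation of $T(k_x)$, we have $i(\tilde\eta)^{I_x^+}\cong\bigoplus_{\nu\in W}\nu\eta$.
* The representation $i(\tilde\eta)$ is irreducible if $\tilde\eta$ has trivial stabilizer in $W$ and $\tilde\eta\circ\alpha^\vee\ne|\cdot|$ for all roots $\alpha$.

Choose a large prime $p_0>|W|$ different from $p$. Choose a good place $u\notin\{w,y,z\}$ with $q_u$ large and $q_u\equiv1\pmod{p_0}$. We can then choose:

* a character $\chi$ of $T(k_u)$ of order $p_0$ such that the characters $\chi\circ\alpha^\vee$ are nontrivial and pairwise distinct;
* an element $t\in T(k_u)$ such that $\lambda(t)^{q-1}\ne1$ for every nonzero sum $\lambda$ of distinct roots.

The character $\chi$ has trivial stabilizer in $W$. A nonempty sum of fewer than $p_0$ roots of unity of order dividing $p_0$ is nonzero, so
$$\kappa:=\sum_{\nu\in W}\chi(\nu t)\ne0.$$
Put $\epsilon(\Pi)=\dim\mathrm{Hom}_{I_u}(\chi,\Pi_u)$, which is $0$ or $1$. If $\epsilon(\Pi)=1$, then $\Pi_u=i(\tilde\chi)$ and $\mathrm{tr}(t\mid\Pi_u^{I_u^+})=\kappa$.

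Let $S=S_0\cup\{w,y,z,u\}$ and $S_1=(S_0\setminus\{v\})\cup\{y\}$. Fix compact open subgroups $U_x$ for $x\in S_1$, with $U_y$ pro-$p$. For a discrete series representation $\delta$ of $G_v$, put
$$a_\delta(\Pi)=m(\Pi)\,EP(\delta,\Pi_v)\,EP(\mathbf 1,\Pi_w)\,\dim\mathrm{Hom}_{\mathbf G(\mathcal O_z)}(\rho_z,\Pi_z)\prod_{x\in S_1}\dim\Pi_x^{U_x}.$$
If $a_\delta(\Pi)\ne0$, then $\phi_{\Pi_v}=\phi_\delta$, $\phi_{\Pi_w}=\phi_{\mathbf 1}$ and $\Pi_z=\pi_z$.

Apply Proposition 4.1 with $U_v=G_{\mathfrak f}$, $U_u=I_u$ and $\rho'=\delta_{\mathfrak f}\boxtimes\chi$, and take the alternating sum over $\mathfrak f\subset\bar{\mathfrak c}$. We obtain
$$\sum_{\Pi\text{ unramified outside }S}a_\delta(\Pi)\,\epsilon(\Pi)=c_0\deg\delta,\tag{4.2}$$
where $c_0\ne0$ does not depend on $\delta$.

Let $\Gamma_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$, and let $\Gamma_{L,S}$ be its subgroup fixing $L$. Fix an element $\tau\in\Gamma_{L,S}$ of an inertia group at $u$ that maps to a generator of $k_u^\times$.

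## 5. Proof of Theorem A

Fix $\phi$, and let $\mathcal C$ be the set of supercuspidal representations of $G_v$ with parameter $\phi$. Let $\mathcal S$ be the set of cuspidal $\Pi$, unramified outside $S$, such that $\Pi_u^{I_u^+}\ne0$ and $a_\pi(\Pi)\ne0$ for some $\pi\in\mathcal C$. For $\Pi\in\mathcal S$, let
$$c_\Pi:\Gamma_{L,S}\to(\hat T/W)(\overline{\mathbb Q}_\ell)$$
send $g$ to the class of the semisimple part of $\sigma_\Pi(g)$.

**Lemma 5.1.** *The set of functions $c_\Pi$, for $\Pi\in\mathcal S$, is finite.*

*Proof.* At each $x\in S$, the restriction of $\phi_{\Pi_x}$ to inertia has finitely many possibilities. At $v$ it is fixed, and at the other places $\Pi_x$ lies in a fixed finite set of Bernstein blocks.

Let $\beta$ be a representation of $\hat G$. The irreducible constituents of $\beta\circ\sigma_\Pi|_{\Gamma_{L,S}}$ are lisse sheaves on a fixed curve, with bounded rank and bounded Swan conductors. By Deligne's finiteness theorem [EK, Theorem 2.1], there are finitely many such sheaves up to twist by characters of the Galois group of the constant field.

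Since $\Pi_z=\pi_z$, the Frobenius eigenvalues at a place above $z$ lie in a fixed finite set. This leaves finitely many twists. Now apply this to finitely many $\beta$ whose characters generate the coordinate ring of $\hat T/W$. ∎

**Lemma 5.2.** *There are a good place $x_0\notin S$ and a spherical function $h\in C_c^\infty(G_{x_0})$ such that $\mathrm{tr}\,\Pi_{x_0}(h)=\epsilon(\Pi)$ for all $\Pi\in\mathcal S$.*

*Proof.* For $\Pi\in\mathcal S$, we have $\epsilon(\Pi)=1$ exactly when $c_\Pi(\tau)$ is the class of $\hat\chi(\tau)$. By Lemma 5.1, continuity and Chebotarev's theorem, there is a Frobenius element $\mathrm{Fr}_{x_0}\in\Gamma_{L,S}$ so close to $\tau$ that
$$c_\Pi(\tau)\ne c_{\Pi'}(\tau)\ \Longrightarrow\ c_\Pi(\mathrm{Fr}_{x_0})\ne c_{\Pi'}(\mathrm{Fr}_{x_0})\qquad(\Pi,\Pi'\in\mathcal S).$$
The place $x_0$ is good. Thus $\epsilon(\Pi)$ is a function of the Satake parameter at $x_0$, which takes finitely many values. Choose $h$ whose Satake transform interpolates this function. ∎

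Define a function $f^v$ on $\mathbf G(\mathbb A^v)$ by the following local factors.

| Place | Factor |
|---|---|
| $w$ | $f_{\mathbf 1}$ |
| $z$ | $\overline{\mathrm{tr}\,\rho_z}/\mathrm{vol}\,\mathbf G(\mathcal O_z)$, extended by zero |
| $u$ | $1_{tI_u^+}/\mathrm{vol}\,I_u^+$ |
| $x_0$ | $h$ |
| $x\in S_1$ | $1_{U_x}/\mathrm{vol}\,U_x$ |
| all others | the unit of the spherical Hecke algebra |

For $\pi\in\mathcal C$, let $f=f_\pi\otimes f^v$. The operator $R(f)$ on $L^2[\mathbf G]$ and its adjoint have image in a finite-dimensional space of cusp forms. Only members of $\mathcal S$ contribute to its trace. By Lemma 5.2 and (4.2),
$$\int_{[\mathbf G]}\sum_{\gamma\in\mathbf G(K)}f(g^{-1}\gamma g)\,dg=\mathrm{tr}\,R(f)=\kappa\sum_{\Pi\in\mathcal S} a_\pi(\Pi)\,\epsilon(\Pi)=\kappa c_0\deg\pi.\tag{5.3}$$

The support of $f$ lies in the compact set $\Omega=(\bigcup_{\mathfrak f\subset\bar{\mathfrak c}}G_{\mathfrak f})\times\mathrm{supp}f^v$, which does not depend on $\pi$. Suppose that $\gamma\in\mathbf G(K)$ has an adelic conjugate in $\Omega$. We claim that $\gamma$ is regular semisimple and elliptic over $K$.

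Since $\alpha(t)\ne1$ for all roots $\alpha$, every element of $tI_u^+$ is conjugate to an element of $T(\mathcal O_u)$ reducing to $t$. So $\gamma$ is regular semisimple.

Suppose that $\gamma$ lies in a proper $K$-parabolic subgroup $P$, and put $a=\det(\mathrm{Ad}\,\gamma\mid\mathrm{Lie}\,R_P)\in K^\times$. At every place except $x_0$, the element $\gamma$ lies in a compact subgroup, so $a$ is a unit there. The product formula gives $a\in\mathbb F_q^\times$. But the reduction of $a$ at $u$ is $\lambda(t)$, for a nonzero sum $\lambda$ of distinct roots. This contradicts the choice of $t$, and proves the claim.

Only finitely many regular semisimple classes of $\mathbf G(K)$ have an adelic conjugate in a given compact set. Indeed, their images in $\mathbf G/\!/\mathbf G$ lie in a set that is discrete and compact. Within the stable class of $\gamma$, they give elements of $H^1(K,\mathbf G_\gamma)$ that are locally trivial outside a fixed finite set of places. For a torus, such elements form a finite group.

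So the left side of (5.3) unfolds to
$$\sum_{\gamma}\mathrm{vol}\big(\mathbf G_\gamma(K)\backslash\mathbf G_\gamma(\mathbb A)\big)\,O_\gamma(f^v)\,O_\gamma(f_\pi),$$
where $O_\gamma$ denotes the orbital integral. The sum runs over a finite set of classes that does not depend on $\pi$, and the volumes are finite.

By §3, $O_\gamma(f_\pi)$ is $\overline{\Theta_\pi(\gamma)}$ if $\gamma$ is elliptic at $v$, and is zero otherwise. Thus there are finitely many elliptic regular $\gamma_i\in G_v$ and constants $c_i$ such that
$$\deg\pi=\sum_ic_i\,\overline{\Theta_\pi(\gamma_i)}\qquad\text{for all }\pi\in\mathcal C.$$
By Theorem E(1), the formal degree is bounded on $\mathcal C$. By Theorem E(2), $\mathcal C$ is finite. With Lemma 2.1, this proves Theorem A. ∎

## 6. Proof of Theorem B

We use the Taylor–Wiles method with Kisin's framed deformations [Ki]. It was adapted to reductive groups over function fields in [BHKT] and [BFHKT]. The use of purity follows [GHS], and the idea of forcing large image by local conditions appears in [BFHKT].

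The group $\hat G$ is simple and adjoint. Let $d$ be its dimension and $r$ its rank. The group $\mathcal G=\hat G\rtimes\mathrm{Gal}(L/K)$ acts faithfully on $\hat{\mathfrak g}$ by $\mathrm{Ad}$.

Fix a discrete series representation $\delta$ of $G_v$, and put $\phi=\phi_\delta$. For $\Pi$ unramified at $x\notin S$, let $t_x(\Pi)$ be the trace of its Satake parameter on $\hat{\mathfrak g}$. This is the eigenvalue of a Hecke operator $T_x$ with coefficients in $\mathbb Z[p^{-1/2}]$. In particular, it is an algebraic number.

Group the finitely many nonzero terms of (4.2) according to the system $(t_x)_{x\notin S}$. Since $\deg\delta\neq0$, some group has a sum $E_0\ne0$. Fix $\Pi_0$ in that group, and put $\sigma=\sigma_{\Pi_0}$.

### 6.1. Large image and the choice of $\ell$

**Lemma 6.1.** *For every $(\ell,\iota)$, the representation $\mathrm{Ad}\,\sigma$ is $\iota$-pure of weight $0$, and $\sigma$ has Zariski dense image in $\mathcal G$.*

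*Proof.* The representation $\Pi_{0,u}=i(\tilde\chi)$ is unitary, so $\overline{\tilde\chi}^{\,-1}$ is $W$-conjugate to $\tilde\chi$. Both characters extend $\chi$, which has trivial stabilizer. So they are equal, and $\tilde\chi$ is unitary.

Each irreducible constituent of $\mathrm{Ad}\,\sigma$ is $\iota$-pure of some weight [LL]. Evaluating its determinant on a Frobenius element at $u$ shows that this weight is $0$.

Let $H$ be the identity component of the Zariski closure of the image of $\sigma$. It is reductive. Let $N\in\mathrm{Lie}\,H$ be the monodromy operator at $w$. Since $\phi_{\Pi_{0,w}}=\phi_{\mathbf 1}$, the Frobenius weights on $\hat{\mathfrak g}$ at $w$ are even, and weight $0$ has multiplicity $r$. By Deligne's theorem on the monodromy filtration [De, 1.8.4], $\ker(\mathrm{ad}\,N)$ has dimension $r$. So $N$ is a regular nilpotent element.

The roots of $\hat G$ take distinct values, all different from $1$, on $\hat\chi(\tau)$. In particular this element is regular, so after conjugation $\sigma(\tau)=\hat\chi(\tau)$. The subspace $\mathrm{Lie}\,H$ is stable under $\sigma(\tau)$, hence under $\hat T$.

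Thus $H\hat T$ is a connected reductive subgroup of maximal rank. Its center consists of semisimple elements that centralize a regular nilpotent element, so it is trivial. By Borel–de Siebenthal, such a subgroup is the connected centralizer of its center. Hence $H\hat T=\hat G$. Then $H$ contains all root subgroups, so $H=\hat G$. ∎

Let $(\phi,N_v)$ be the Frobenius-semisimple Weil–Deligne parameter of $\sigma$ at $v$. It is tempered, by purity and [De, 1.8.4]. By (P3), Theorem B for $\delta$ is equivalent to the vanishing of the invariants of $(\phi,N_v)$ on $\hat{\mathfrak g}$.

As $(\ell,\iota)$ varies, the representations $\mathrm{Ad}\,\sigma$ correspond to a single cuspidal representation of $\mathrm{GL}_d(\mathbb A)$. By local–global compatibility for $\mathrm{GL}_d$ [LL], the vanishing condition does not depend on $(\ell,\iota)$. So we may choose $\ell$ freely.

Every continuous L-homomorphism to $\mathcal G(\overline{\mathbb Q}_\ell)$ has a $\hat G$-conjugate with values in $\mathcal G(\overline{\mathbb Z}_\ell)$. Let $\bar{\mathfrak g}$ be the reduction of $\mathrm{Ad}\,\sigma$, and let $\Gamma^{geo}\subset\Gamma_S$ be the subgroup fixing $\overline{\mathbb F}_q$. Choose $\ell$ so large that:

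1. $\ell>\max(p,p_0,2d+2)$, and the Killing form of $\hat{\mathfrak g}$ is nondegenerate modulo $\ell$;
2. $\bar{\mathfrak g}$ is absolutely irreducible under $\Gamma^{geo}$;
3. the distinct systems $(t_x)_{x\notin S}$ occurring in (4.2) remain distinct modulo the maximal ideal of $\overline{\mathbb Z}_\ell$.

For condition 2 we use [BGP, Theorem 6.11]. It states that almost all reductions of an absolutely irreducible compatible system with connected monodromy groups are absolutely irreducible on the geometric fundamental group. It applies to $\mathrm{Ad}\,\sigma|_{\Gamma_{L,S}}$, by [LL] and Lemma 6.1.

Let $\bar\Gamma$ and $\bar\Gamma^{geo}$ be the images of $\Gamma_S$ and $\Gamma^{geo}$ in $\mathrm{GL}(\bar{\mathfrak g})$. By Guralnick [Gu], a faithful irreducible module of dimension at most $\ell-3$ for a finite group in characteristic $\ell$ has vanishing $H^1$. So
$$H^1(\bar\Gamma,\bar{\mathfrak g})=H^1(\bar\Gamma^{geo},\bar{\mathfrak g})=0.\tag{6.2}$$

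Consider the L-homomorphisms to $\mathcal G(\overline{\mathbb F}_\ell)$ whose adjoint representation is isomorphic to $\bar{\mathfrak g}$. They factor through $\bar\Gamma$. By (6.2), each has an open $\hat G$-orbit in the variety $\mathrm{Hom}(\bar\Gamma,\mathcal G)$, so they form finitely many conjugacy classes.

Choose representatives $\bar\sigma_i$ with $\bar\sigma_i(\tau)\in\hat T$. The roots take distinct values different from $1$ on $\bar\sigma_i(\tau)$, so its centralizer in $\hat G$ is $\hat T$. Fix an $\ell$-adic integer ring $\mathcal O$, with uniformizer $\varpi$ and finite residue field $k$, such that all $\bar\sigma_i$ take values in $\mathcal G(k)$.

### 6.2. Taylor–Wiles places

Put $h=\dim_kH^1(\Gamma_S,\bar{\mathfrak g}(1))$.

**Lemma 6.3.** *For each $j\ge1$, there is a set $Q$ of $h$ good places outside $S$ such that:*

* *for $x\in Q$, we have $q_x\equiv1\pmod{\ell^j}$, and some Frobenius element at $x$ has the same image as $\tau$ in $\bar\Gamma$;*
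* *the map $H^1(\Gamma_S,\bar{\mathfrak g}(1))\to\bigoplus_{x\in Q}H^1(K_x,\bar{\mathfrak g}(1))$ is injective.*

*Proof.* Let $c$ be a cocycle with nonzero class, and let $\Gamma'=\ker(\Gamma^{geo}\to\bar\Gamma)$. By condition 2, (6.2) and inflation–restriction, $c|_{\Gamma'}\neq0$. By irreducibility, $c(\Gamma')$ spans $\bar{\mathfrak g}$.

Since $(\tau-1)\bar{\mathfrak g}\ne\bar{\mathfrak g}$, some $g\in\Gamma'\tau$ satisfies $c(g)\notin(g-1)\bar{\mathfrak g}$. This $g$ fixes all roots of unity. Any place with a Frobenius element close enough to $g$ satisfies the first condition, and $c$ is nonzero there. Such places exist by Chebotarev's theorem.

Repeat until the kernel is zero. This takes at most $h$ places. If necessary, add further places with Frobenius elements close to $\tau$. ∎

Let $\Delta_Q$ be the maximal $\ell$-group quotient of $\prod_{x\in Q}T(k_x)$. It is a product of $rh$ cyclic groups, each of order at least $\ell^j$. Put $I_Q=\prod_{x\in Q}I_x$.

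Call a cuspidal $\Pi$ *congruent* if it is unramified outside $S\cup Q$ and $t_x(\Pi)\equiv t_x(\Pi_0)$ for all $x\notin S\cup Q$. By Chebotarev and Brauer–Nesbitt, $\sigma_\Pi$ is then conjugate to a lift of some $\bar\sigma_i$.

**Lemma 6.4.** *For every character $\xi$ of $\Delta_Q$, there is a congruent $\Pi$ with $\phi_{\Pi_v}=\phi$ and $\mathrm{Hom}_{I_Q}(\xi,\Pi_Q)\ne0$.*

*Proof.* It suffices to show that
$$E(\xi)=\sum_{\Pi\text{ congruent}}a_\delta(\Pi)\,\epsilon(\Pi)\dim\mathrm{Hom}_{I_Q}(\xi,\Pi_Q)$$
is nonzero. We first show that $E(\xi)=E(1)$.

Expand the two Euler–Poincaré pairings over facets at $v$ and $w$. Then $E(\xi)$ is an alternating sum of the dimensions of the congruent parts of spaces
$$\mathrm{Hom}_{\mathbb U}(\varrho\otimes\xi,C^\infty[\mathbf G]).$$
Here $\mathbb U\subset\mathbf G(\mathbb A)$ is compact open with pro-$p$ component at $y$, and $\varrho=\delta_{\mathfrak f}\boxtimes\chi\boxtimes\rho_z$.

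Choose a stable lattice $\mathcal L$ in $\varrho^\vee$ over an $\ell$-adic integer ring containing $p^{1/2}$ and the values of $\xi$. Equivariant functions with values in $\mathcal L\otimes\xi^{-1}$ form a lattice in the space above, namely
$$M(\xi)=\bigoplus_{g\in[\mathbf G]/\mathbb U}(\mathcal L\otimes\xi^{-1})^{\mathbb U\cap g^{-1}\mathbf G(K)g}.$$
It has finite rank and is stable under the operators $T_x$, for $x\notin S\cup Q$.

The groups $\mathbb U\cap g^{-1}\mathbf G(K)g$ are finite $p$-groups, so taking invariants commutes with reduction. The character $\xi$ has trivial reduction. Hence $M(\xi)$ and $M(1)$ have the same reduction as Hecke modules. Their localizations at the maximal ideal defined by $\Pi_0$ therefore have equal rank. This gives $E(\xi)=E(1)$.

Now let $\Pi$ contribute to $E(1)$, and let $x\in Q$. Then $\Pi_x$ is a subquotient of an unramified principal series, with some parameter $s\in\hat T$. The eigenvalues of $\mathrm{Ad}\,s$ reduce to those of $\tau$ on $\bar{\mathfrak g}$. So the root values of $s$ are distinct, and none is congruent to $1\equiv q_x^{\pm1}$. The principal series is therefore irreducible. Thus $\Pi_x$ is unramified and $\dim\Pi_x^{I_x}=|W|$.

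By Chebotarev's theorem, the congruence of $t_x(\Pi)$ with $t_x(\Pi_0)$ extends to all $x\notin S$. By condition 3, $\Pi$ lies in the group of terms containing $\Pi_0$. Hence $E(1)=|W|^hE_0\ne0$. ∎

### 6.3. Deformation rings

Let $R_{i,Q}$ be the universal deformation ring over $\mathcal O$ of $\bar\sigma_i$, regarded as a representation of $\Gamma_{S\cup Q}$. It exists because $H^0(\Gamma_S,\bar{\mathfrak g})=0$.

At $x\in Q$, every deformation is conjugate to a unique lift of $\bar\sigma_i|_{\mathrm{Gal}_{K_x}}$ with values in $\hat T$ [BHKT, §5]. Restriction to inertia makes $R_{i,Q}$ an $\mathcal O[\Delta_Q]$-algebra. Its quotient by the augmentation ideal is $R_{i,\emptyset}$.

**Lemma 6.5.** *The $\mathcal O[\Delta_Q]$-module $R_{i,Q}$ has a finite number of generators that is bounded independently of $Q$.*

*Proof.* By Nakayama's lemma, it suffices to show that $R_{i,\emptyset}$ is finite over $\mathcal O$.

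Let $R'$ be the fixed-determinant deformation ring of the $d$-dimensional representation $\bar{\mathfrak g}$ of $\Gamma_S$. This representation is geometrically absolutely irreducible, and $\ell\nmid2d$. So $R'$ is finite over $\mathcal O$, by de Jong [dJ, Theorem 3.5] and Gaitsgory's proof of de Jong's conjecture [Ga].

The Killing form splits the inclusion $\mathrm{ad}:\bar{\mathfrak g}\to\mathrm{End}^0(\bar{\mathfrak g})$. Hence $\mathrm{Ad}$ is injective on the tangent spaces of the deformation functors. So $R'\to R_{i,\emptyset}$ is surjective. ∎

For $x\in S$, let $R^\square_{i,x}$ be the ring of lifts of $\bar\sigma_i|_{\mathrm{Gal}_{K_x}}$. Adding a framing at each $x\in S$ replaces $R_{i,Q}$ by a power series ring $R_{i,Q}[[\mathbf X]]$ in $d|S|$ variables.

**Lemma 6.6.** *The ring $R_{i,Q}[[\mathbf X]]$ is topologically generated by $rh$ elements over $\widehat\bigotimes_{x\in S}R^\square_{i,x}$.*

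*Proof.* Let $\mathrm{Sel}$ be the kernel of $H^1(\Gamma_{S\cup Q},\bar{\mathfrak g})\to\bigoplus_{x\in S}H^1(K_x,\bar{\mathfrak g})$. Write $h^a_x=\dim H^a(K_x,\bar{\mathfrak g})$. The relative tangent space has dimension $\dim\mathrm{Sel}+\sum_{x\in S}h_x^0$.

The module $\bar{\mathfrak g}$ is self-dual, so the dual Selmer group is the kernel in Lemma 6.3, which is zero. The global invariants of $\bar{\mathfrak g}$ and $\bar{\mathfrak g}(1)$ vanish. The Greenberg–Wiles formula [NSW, 8.7.9] gives
$$\dim\mathrm{Sel}+\sum_{x\in S}h^0_x=\sum_{x\in Q}(h^1_x-h^0_x).$$
For $x\in Q$, the local Euler characteristic formula and local duality give $h_x^1-h_x^0=h^2_x=\dim\bar{\mathfrak g}^{\tau}=r$. ∎

Let $R^\phi_{i,v}$ be the quotient of $R^\square_{i,v}$ by the intersection of the kernels of those $\overline{\mathbb Z}_\ell$-points whose semisimplification on $W_F$ is $\phi$.

**Lemma 6.7.** *We have $\dim R^\square_{i,x}/\varpi\le d$ for all $x\in S$. If no pair $(\phi,N)$ is discrete, then $\dim R^\phi_{i,v}/\varpi\le d-1$.*

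*Proof.* Let $Z_x$ be the $\mathcal O$-scheme of L-homomorphisms from the discretized Weil group of $K_x$ that are trivial on the kernel of $\bar\sigma_i$ in wild inertia. It is flat, of finite type and of relative dimension $d$ [DHKM; FS, Theorem VIII.1.3]. The discretized Weil group is dense in the Galois group, so $R^\square_{i,x}$ is a quotient of a completed local ring of $Z_x$. This gives the first claim.

By Grothendieck's monodromy theorem and Jordan decomposition, every continuous $\ell$-adic parameter with semisimplification $\phi$ is conjugate to one of the form
$$\mathrm{Fr}^a\omega\longmapsto\phi(\mathrm{Fr}^a\omega)\,\mathbf u^a\exp(t_\ell(\omega)N).$$
Here $\omega$ lies in inertia and $t_\ell$ is the tame character. The operator $N$ lies in a fixed finite set by (P3), and $\mathbf u$ is a unipotent element of $C_N=Z_{\hat G}(\phi,N)$.

If $(\phi,N)$ is not discrete, then $C_N$ contains a nontrivial torus. Its unipotent elements then form a proper closed subvariety $\mathcal U_N$ of $C_N^\circ$. So the parameters in question lie in the images of finitely many varieties $\hat G\times^{C_N}\mathcal U_N$, each of dimension at most $d-1$.

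The reduced closure of these points in $Z_v$ is flat over $\mathcal O$, with generic fiber of dimension at most $d-1$. Its special fiber therefore has dimension at most $d-1$. If $R^\phi_{i,v}$ is nonzero, it is a quotient of a completed local ring of this closure. ∎

### 6.4. The dimension count

Assume that no pair $(\phi,N)$ is discrete. We derive a contradiction.

Let $B_i$ be the quotient of $R_{i,Q}$ by the intersection of the kernels of those $\overline{\mathbb Z}_\ell$-points whose semisimplification on $W_F$ is $\phi$. Put
$$B=\prod_i\prod_{\nu\in W^Q}B_i,$$
where the $\mathcal O[\Delta_Q]$-algebra structure on the factor $(i,\nu)$ is twisted by $\nu$. Put $\bar B=B[[\mathbf X]]/\varpi$ and $g=d|S|+rh$. These rings have three properties.

**(a)** By Lemma 6.5, $B$ is generated by $m$ elements as an $\mathcal O[\Delta_Q]$-module, with $m$ independent of $j$.

**(b)** The module $B$ is faithful. Indeed, for each character $\xi$, Lemma 6.4 gives a point of some $B_i$. By (P2) at the places of $Q$, this point induces a $W^Q$-conjugate of $\xi$ on $\Delta_Q$. So every character of $\mathcal O[\Delta_Q]$ factors through $B$. In particular, the zeroth Fitting ideal of $B$ is zero.

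**(c)** The ring $\bar B$ is a quotient of a complete Noetherian semilocal $k$-algebra of dimension at most $g-1$ that does not depend on $j$. Indeed, the map $R^\square_{i,v}\to B_i[[\mathbf X]]$ factors through $R^\phi_{i,v}$. This is checked on the points defining $B_i$, with all specializations of $\mathbf X$, since a change of framing only conjugates the local representation. Now apply Lemmas 6.6 and 6.7.

Let $A$ be a power series ring over $k$ in $g$ variables, with maximal ideal $\mathfrak n$. There is a surjection $A\to k[\Delta_Q][[\mathbf X]]$ with kernel contained in $\mathfrak n^{\ell^j}$. Given $b\ge1$, choose $j$ with $\ell^j\ge mb$, and put
$$M=\bar B/\mathfrak n^{mb}\bar B.$$

Fitting ideals commute with base change. So by (b), the zeroth Fitting ideal of $M$ over $A/\mathfrak n^{mb}$ is zero. For a module with $m$ generators, this ideal contains the $m$-th power of the annihilator. Thus if $f\in A$ kills $M$, then $f^m\in\mathfrak n^{mb}$, and so $f\in\mathfrak n^b$. Since $M$ is an $A$-algebra, $A/\mathrm{Ann}_AM$ embeds in $M$. Therefore
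$$\dim_kM\ge\dim_kA/\mathfrak n^b\ge b^g/g!.$$

On the other hand, $\dim_k\bar B/\mathfrak n\bar B\le m$ by (a). So the Jacobson radical $\mathfrak r$ of $\bar B$ satisfies $\mathfrak r^m\subset\mathfrak n\bar B$. By (c) and the Hilbert–Samuel theorem,
$$\dim_kM\le\dim_k\bar B/\mathfrak r^{m^2b}\le C\,b^{g-1},$$
with $C$ independent of $b$ and $j$.

The two bounds contradict each other for large $b$. So some pair $(\phi,N)$ is discrete, and it is unique by (P3). With Lemma 2.1, this proves Theorem B. ∎

## 7. The corollaries

*Proof of Corollary C.* Theorem B defines $\varphi_\delta$ for every essentially square-integrable representation $\delta$ of every Levi subgroup. If $\delta$ has unitary central character, then $\varphi_\delta$ is tempered, by (P1) and (P3).

By the classifications of Harish-Chandra and Langlands, an irreducible $\pi$ determines a triple $(M,\delta,\eta)$ up to conjugacy. Here $\delta$ is a unitary discrete series representation of a Levi subgroup $M$, and $\eta$ is a positive real unramified character of $M(F)$. The representation $\pi$ is a subquotient of the representation induced from $\delta\otimes\eta$. Define $\varphi_\pi$ to be the composite of $\varphi_{\delta\otimes\eta}$ with ${}^LM\to{}^LG$.

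By (P1), $\varphi_\pi^{ss}=\phi_\pi$, so the fibers are finite by Theorem A. Both $\pi$ and $\varphi_\pi$ are tempered exactly when $\eta=1$. If $M=G$, then $\pi$ is essentially square-integrable and $\varphi_\pi$ is discrete. If $M\ne G$, then $\pi$ is not essentially square-integrable. In that case $\varphi_\pi$ factors through a proper Levi subgroup, so it is not discrete. ∎

*Proof of Corollary D.* By Theorem B, the $(2n+1)$-dimensional representation $\varphi_\pi$ is a multiplicity-free sum of orthogonal representations $\rho'\boxtimes S_a$. Let $\mathcal J$ be the set of $a$ such that $\rho\boxtimes S_a$ occurs. All elements of $\mathcal J$ have the same parity.

Gan and Lomelí [GLo, §6] express the Plancherel measure through Galois $\gamma$-factors. This part of their paper does not use the working hypothesis. These factors depend only on semisimplifications. So by (P2), up to a nowhere vanishing entire factor,
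$$\mu(s)=\gamma(s,\rho\otimes\varphi_\pi,\psi)\,\gamma(-s,\rho^\vee\otimes\varphi_\pi,\bar\psi)\,\gamma(2s,\wedge^2\rho,\psi)\,\gamma(-2s,\wedge^2\rho^\vee,\bar\psi).$$

For real $s\ge1$, the last two factors are finite and nonzero. In the first two, each $a\in\mathcal J$ contributes a pole at $(a+1)/2$ and a zero at $(a-1)/2$, and nothing else contributes. So the order of the pole of $\mu$ at a real point $s\ge1$ is
$$1_{\mathcal J}(2s-1)-1_{\mathcal J}(2s+1).$$

By Harish-Chandra and Silberger, $\mu$ has no zero at real $s>0$, and the induced representation is reducible there exactly when $\mu$ has a pole (see [Wa] and [GLo, Lemma 7.6]). The absence of zeros shows that $a\in\mathcal J$ and $a\ge3$ imply $a-2\in\mathcal J$. Hence $\mu$ has a pole at $s\ge1$ exactly when $2s-1=\max\mathcal J$. Both assertions follow. ∎

## References

[BFHKT] G. Böckle, T. Feng, M. Harris, C. Khare, J. Thorne, *Cyclic base change of cuspidal automorphic representations over function fields*, arXiv:2205.04499.

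[BGP] G. Böckle, W. Gajda, S. Petersen, *On the semisimplicity of reductions and adelic openness for E-rational compatible systems over global function fields*, arXiv:1901.03654.

[BHKT] G. Böckle, M. Harris, C. Khare, J. Thorne, *$\hat G$-local systems on smooth projective curves are potentially automorphic*, Acta Math. 223 (2019).

[BHS] C. Blondel, G. Henniart, S. Stevens, *Reducibility points and characteristic $p$ local fields I: Simple supercuspidal representations of symplectic groups*, arXiv preprint (2024).

[CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Moduli of Langlands parameters*, J. Eur. Math. Soc. 27 (2025).

[dJ] A. J. de Jong, *A conjecture on arithmetic fundamental groups*, Israel J. Math. 121 (2001).

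[EK] H. Esnault, M. Kerz, *A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)*, Acta Math. Vietnam. 37 (2012).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Ga] D. Gaitsgory, *On de Jong's conjecture*, Israel J. Math. 157 (2007).

[GHS] W. T. Gan, M. Harris, W. Sawin, *Local parameters of supercuspidal representations*, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.

[Gi] P. Gille, *Unipotent subgroups of reductive groups in characteristic $p>0$*, Duke Math. J. 114 (2002).

[GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.

[GLo] W. T. Gan, L. Lomelí, *Globalization of supercuspidal representations over function fields and applications*, J. Eur. Math. Soc. 20 (2018).

[Gu] R. Guralnick, *Small representations are completely reducible*, J. Algebra 220 (1999).

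[GV] R. Ganapathy, S. Varma, *On the local Langlands correspondence for split classical groups over local function fields*, J. Inst. Math. Jussieu 16 (2017).

[HL] G. Henniart, B. Lemaire, *Représentations des espaces tordus sur un groupe réductif connexe $p$-adique*, Astérisque 386 (2017).

[Ki] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. 170 (2009).

[KST] J.-L. Kim, S. W. Shin, N. Templier, *Asymptotics and local constancy of characters of $p$-adic groups*, arXiv:1602.01758.

[LH] S. D. Li-Huerta, *Local-global compatibility over function fields*, arXiv preprint (2023).

[LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[LRS] G. Laumon, M. Rapoport, U. Stuhler, *$\mathcal D$-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).

[MS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive $p$-adic groups via their buildings*, J. Reine Angew. Math. 647 (2010).

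[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[OS] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013).

[Ro] A. Roche, *Types and Hecke algebras for principal series representations of split reductive $p$-adic groups*, Ann. Sci. ÉNS 31 (1998).

[Rod] F. Rodier, *Décomposition de la série principale des groupes réductifs $p$-adiques*, Lecture Notes in Math. 880 (1981).

[Se1] J.-P. Serre, *Cohomologie des groupes discrets*, Ann. of Math. Studies 70 (1971).

[Se2] J.-P. Serre, *Trees*, Springer, 1980.

[Si] A. Silberger, *Isogeny restrictions of irreducible admissible representations are finite direct sums of irreducible admissible representations*, Proc. Amer. Math. Soc. 73 (1979).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

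[Sz] A. Szumowicz, *Uniform bounds on the Harish-Chandra characters*, arXiv:2303.01752.

[Vi] E. B. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996).

[VL] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).
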